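\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\IG}{IG}

\title{Localization up to the Critical Point for\\
Linearly Edge Reinforced Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that the linearly edge reinforced random walk has no null
  recurrent phase on any unimodular transitive graph whose balls grow at
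  least like $\exp((\log r)^{25})$. There is a critical initial weight below
  which the walk is positive recurrent and above which it is transient. This
  extends Pemantle's theorem from regular trees to all non-amenable Cayley
  graphs, and to all Cayley graphs of exponential or stretched exponential
  growth. The same holds for the vertex reinforced jump process. The proof
  rests on an exact formula for the influence of an edge and on a Poincar\'e
  inequality for the mixing measure, both valid on every graph and at every
  strength of reinforcement.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite connected graph with a marked vertex $o$, and let
$a>0$. The {\bf linearly edge reinforced random walk} (LRRW) of Coppersmith
and Diaconis starts at $o$. At each step it picks one of the edges at its
current position, with probability proportional to $a$ plus the number of
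earlier crossings of that edge. Although it remembers its entire past, it has
the law of a reversible Markov chain with random edge weights $(W_e)$, see
\cite{MR}. It is {\bf positive recurrent} when $\sum_e W_e<\infty$. The walk
is then localized: it spends a positive fraction of its time at $o$.

On a regular tree the weights can be built from independent P\'olya urns.
Pemantle \cite{Pem} used this to find a number $a_c$ such that the walk is
positive recurrent for $a<a_c$ and transient for $a>a_c$. Graphs with cycles
took much longer. Angel, Crawford and Kozma \cite{ACK} and Sabot and Tarr\`es
\cite{ST} proved positive recurrence for small $a$ on every graph of bounded
degree. Transience for large $a$ was proved in \cite{ACK} for non-amenable
graphs, and by Disertori, Sabot and Tarr\`es \cite{DST} for $\Z^d$, $d\ge3$.
Poudevigne \cite{Pou} then showed that transience is monotone in $a$, so that
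a single value separates recurrence from transience.

These results leave a gap. Localization is obtained from a small parameter,
and nothing says that it lasts until the walk becomes transient. There might
be an interval of values of $a$ on which the walk is recurrent but not
localized. As far as we know, such an interval has not been excluded on any
transitive graph with a phase transition other than a tree. We exclude it on a
large class of graphs.

Let $B_r$ be the ball of radius $r$ around $o$. We say that $G$ {\bf grows
fast} if
\begin{equation}\label{E:growth}
  |B_r|\ge\exp\big((\log r)^{25}\big)\qquad\text{for all large }r.
\end{equation}

\begin{theorem}\label{T:LRRW}
  Let $G$ be a unimodular transitive graph which grows fast. There is
  $a_c\in(0,\infty)$ such that the LRRW on $G$ is a.s.\ positive recurrent
  for every $a<a_c$ and a.s.\ transient for every $a>a_c$. Moreover, for
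  $a<a_c$ we have $\sum_e\sqrt{W_e}<\infty$ a.s.
\end{theorem}

Cayley graphs are unimodular and transitive. So the theorem applies to every
group of exponential or stretched exponential growth, amenable or not, with
any finite set of generators. Grigorchuk's gap conjecture \cite{Gri} would
imply that \eqref{E:growth} fails only for virtually nilpotent groups. We have
made no effort with the number $25$.

Let us say what we do not prove. Graphs of polynomial growth, $\Z^d$ among
them, are not covered. We say nothing about $a=a_c$. Finally, we obtain
summability of the weights, but not the exponential decay which \cite{ACK,ST}
prove for small $a$.

\subsection{The jump process}

Given positive rates $(J_e)$, the {\bf vertex reinforced jump process} (VRJP)
moves from $x$ to a neighbor $y$ at rate $J_{xy}(1+L_y)$, where $L_y$ is the
time already spent at $y$. Sabot and Tarr\`es \cite{ST} showed that its
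sequence of vertices is a random walk with random weights
$W_{xy}=J_{xy}e^{u_x+u_y}$, where $u_o=0$, and that $u$ is the field of the
supersymmetric hyperbolic $\sigma$ model of \cite{DSZ}. They also showed that
if the $J_e$ are i.i.d.\ $\Gamma(a,1)$ variables, then this sequence is the
LRRW. On trees the VRJP is well understood, see \cite{BS,PW}.

\begin{theorem}\label{T:VRJP}
  Let $G$ be as in Theorem~\ref{T:LRRW}. There is $a_c\in(0,\infty)$ such
  that the VRJP with all rates equal to $a$ is a.s.\ transient for $a>a_c$,
  while for $a<a_c$ we have $\sum_x e^{u_x}<\infty$ a.s., so that it is
  positive recurrent.
\end{theorem}

We prove the two theorems together. From now on ``the walk with parameter
$a$'' refers to either of the two cases, $J_e=a$ or $J_e$ i.i.d.\
$\Gamma(a,1)$.

\subsection{From large mass to transience}

Kill the VRJP at a small rate $\rho$. In the $\sigma$ model this is a magnetic
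field. There is then a random {\em effective weight} $w$ between $o$ and the
cemetery, defined in \S\ref{S:facts}. The ratio $w/\rho$ is a regularized form
of the mass $\sum_x e^{u_x}$, and the walk is transient if $w$ stays away from
zero as $\rho\to0$. The following criterion says that once the mass is large,
a slight increase of $a$ makes the walk transient.

\begin{theorem}\label{T:criterion}
  Let $G$ be as in Theorem~\ref{T:LRRW}. For all $a_0,\eps>0$ there is
  $\ell_0$ with the following property. Suppose that $a\ge a_0$,
  $\ell\ge\ell_0$ and $0<\rho\le e^{-\ell}$, and that with these parameters
  \[
    \E\log\Big(1+\frac{e^\ell\rho}{w}\Big)\le1 .
  \]
  Then the walk with parameter $ae^\eps$ and no killing is a.s.\ transient.
\end{theorem}

Here is the idea. We differentiate a suitable function of $w$ with respect to
$a$ and with respect to $\rho$. Both derivatives turn out to be quadratic
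forms in one random function $h$. The first is a Dirichlet form, whose
conductances are typically of size $w$. The second is $\rho\sum_x h(x)^2$. If
$w\gg\rho$ and $G$ expands well, the first is much the larger, so a very small
increase of $a$ makes up for halving $\rho$. This doubles $w/\rho$ and makes
the next halving cheaper. We reach $\rho=0$ at a finite total cost.

Comparing two derivatives in this way is the method of Aizenman and Barsky
\cite{AB} and of Aizenman and Grimmett \cite{AG} in percolation. Two
difficulties are particular to our case. The gradient of $h$ might sit on the
rare edges whose conductance is small, and $h$ might be so spread out that the
expansion of $G$ is of no use. The Poincar\'e inequality of \S\ref{S:conc}
deals with the first, and a flow estimate in \S\ref{S:flow} with the second.
We give the central argument first, in \S\ref{S:proof}, and deduce
Theorems~\ref{T:LRRW} and~\ref{T:VRJP} in \S\ref{S:rec}.

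\subsection{Notations}

For an edge $e=\{x,y\}$ we put $\nabla_e f=|f(x)-f(y)|$. We write
$L(J)=1+\log_+(1/J)$. We fix $a_0>0$ and always take $a\ge a_0$. The letters
$c$ and $C$ stand for positive constants which depend at most on $G$ and
$a_0$.

We denote by $\IG(\omega)$ the inverse Gaussian law with density
\begin{equation}\label{E:IG}
  \sqrt{\frac{\omega}{2\pi s^3}}\exp\Big(-\frac{\omega(s-1)^2}{2s}\Big),
  \qquad s>0 .
\end{equation}
If $X$ has this law, then $\E X=1$, $\E X^{-1}=1+1/\omega$, and
$\omega(X-1)^2/X$ is the square of a standard Gaussian. Also, $X/\omega$ is
distributed as the time at which a Brownian motion with drift $\omega$ hits
$1$.

Unimodularity means that the mass transport principle holds:
$\sum_x f(o,x)=\sum_x f(x,o)$ for every $f\ge0$ invariant under the
automorphisms of $G$. On such a graph, a finite set $A$ with $2|A|\le|B_r|$
has at least $|A|/2r$ boundary edges (\cite{CSC}, \cite[Lemma 10.46]{LP}). By
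Cheeger's inequality it follows that
\begin{equation}\label{E:FK}
  \sum_x f(x)^2\le Cr^2\sum_e(\nabla_e f)^2
  \qquad\text{whenever }2|\operatorname{supp}f|\le|B_r| .
\end{equation}

\subsection{What we take from Sabot, Tarr\`es and Zeng}\label{S:facts}

Consider a finite connected graph with $N$ vertices and deterministic weights
$J_e>0$. Parallel edges are allowed. For a vertex $z$, let $\P_z$ be the law
of $\psi=e^u$, where $u_z=0$ and the other coordinates have the probability
density
\begin{equation}\label{E:density}
  (2\pi)^{-\frac{N-1}2}\,
  e^{-\sum_{\{x,y\}}J_{xy}(\cosh(u_x-u_y)-1)-\sum_x u_x}
  \Big(\sum_{\mathcal T}\prod_{\{x,y\}\in\mathcal T}
  J_{xy}\psi_x\psi_y\Big)^{1/2}.
\end{equation}
Here $\mathcal T$ runs over spanning trees. This is the mixing measure of the
VRJP started at $z$ \cite{ST}. If $\psi$ is regarded up to a constant factor,
then \eqref{E:density} shows that
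\begin{equation}\label{E:reroot}
  d\P_y/d\P_z=\psi_y/\psi_z .
\end{equation}

Put $\beta_x=\frac12\sum_y J_{xy}\psi_y/\psi_x$ and $H=2\beta-J$, so that
$H\psi=0$. For a nonempty set $U$ of vertices let
$\FF_U=\sigma(\beta_x:x\notin U)$. Solving $H\psi=0$ outside $U$ gives
$\psi=\sum_{y\in U}\psi_y m^U_y$, with non-negative $\FF_U$-measurable
functions $m^U_y$. The off-diagonal entries of the Schur complement of $H$ on
$U$ are denoted $-J^U_{xy}$, and $J^U_{xy}$ is called the effective weight.
The difference $J^U_{xy}-J_{xy}$ is non-negative and $\FF_U$-measurable.
Neither it nor $m^U_y$ involves the weights of edges inside $U$.

\begin{theorem}[\cite{STZ}, {\cite[Lemma 5]{SZ}}, \cite{LW}]\label{T:restrict}
  Let $z\in U$. Under $\P_z$, the variables $(\beta_x)_{x\notin U}$ have the
  same law as in the graph where $U$ is contracted to a single root vertex.
  Given $\FF_U$, the restriction of $\psi$ to $U$ has the law $\P_z$
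  associated with the weights $J^U$.
\end{theorem}

In particular, the law on $\FF_U$ depends neither on $z\in U$ nor on the
weights inside $U$. If $U=\{z,y\}$, then $\psi_y/\psi_z$ has law
$\IG(J^U_{zy})$ given $\FF_U$.

Now return to $G$. Take $B_n$, add a vertex $\delta$, and redirect to $\delta$
the edges which leave $B_n$. Join each $x\in B_n$ to $\delta$ by one more
edge, of weight $\rho\ge0$. We call these the killing edges, and the others
ordinary. Unless another root is indicated we use $\P_\delta$, with
$\psi_\delta=1$. Let $g$ be the inverse of $H$ restricted to $B_n$, and let
$\eta_x\ge\rho$ be the total weight from $x$ to $\delta$. Then
\begin{equation}\label{E:green}
  \psi_x=\sum_y g(x,y)\eta_y\ge\rho\sum_y g(x,y),\qquad
  \frac{g(o,x)}{\psi_x}=\frac{m^U_x(o)}{J^U_{x\delta}}
  \quad\text{for }U=\{x,\delta\}.
\end{equation}
For $U=\{o,\delta\}$ we abbreviate $w=J^U_{o\delta}$, $m=m^U_o$ and
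$\bar m=m^U_\delta$. Thus $m=g(o,\cdot)/g(o,o)$ and
\begin{equation}\label{E:w}
  w=\sum_x\eta_x m(x)\ge\rho\sum_x m(x)\ge\rho .
\end{equation}
Put $R=\bar m/m$ on $B_n$. The function $h$ mentioned above is
\begin{equation}\label{E:h}
  h(x)=\frac{\psi_o m(x)}{\psi_x}=\frac{\psi_o}{\psi_o+R(x)}
  =\frac{w\,g(o,x)}{\psi_x},\qquad h(\delta)=0 .
\end{equation}
It is the probability, given the environment, that the walk from $x$ reaches
$o$ before $\delta$.

By Theorem~\ref{T:restrict}, the laws of $(J,\beta)$ for different $n$ are
marginals of one field on $G$. This field is invariant under automorphisms and
finitely dependent, hence ergodic. On its probability space $g$ and $m$
increase with $n$, and $\psi_x$ is a positive martingale, whose limit does not
depend on the choice of exhaustion. We mark limits by a superscript $\infty$.
For $\rho>0$ we have $\psi^\infty>0$, and $w=\psi_o/g(o,o)$ converges. Its
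limit is the $w$ of Theorem~\ref{T:criterion}.

\begin{theorem}[{\cite[Theorem 1 and its proof]{SZ}}]\label{T:SZ}
  Let $\rho=0$. Then $g^\infty$ is a.s.\ finite, and the laws $\P_o$ on
  $B_n\cup\{\delta\}$ converge to the law of an environment $e^u$ for the
  VRJP on $G$. This environment can be coupled with $\beta$ so that a.s.\ one
  of the following holds. Either $\psi^\infty>0$ everywhere and the walk is
  transient, or $\psi^\infty=0$ everywhere, the walk is recurrent and
  $e^u=m^\infty$.
\end{theorem}

By ergodicity, each alternative has probability $0$ or $1$.

\section{Proof of Theorem~\ref{T:criterion}}\label{S:proof}

\subsection{The influence of an edge}

Poudevigne \cite{Pou} proved that $\E f(\psi_o)$ decreases in each weight when
$f$ is convex, by reducing the question to two vertices. We use his reduction,
but we need the value of a derivative and not only its sign.

\begin{lemma}\label{L:Russo}
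  Consider $B_n\cup\{\delta\}$ with arbitrary deterministic weights such that
  all $\eta_x>0$. For every edge $e$, the function $\E[1/w]$ is convex in
  $J_e$, and for either endpoint $i$ of $e$,
  \[
    D_e:=-\frac{\partial}{\partial J_e}\,\E\Big[\frac1w\Big]
    =\E\Big[\frac{\psi_i\,(\nabla_e h)^2}{w^2}\Big].
  \]
\end{lemma}

\begin{proof}
  We have $\E[1/w]=\E g(o,o)$, because $g(o,o)=\psi_o/w$. Let
  $U=e\cup\{\delta\}$ and condition on $\FF_U$. Put $\alpha_x=m^U_x(o)$. Then
  $g(o,o)$ is $\sum_{x,y\in U\setminus\delta}\alpha_x g(x,y)\alpha_y$ plus an
  $\FF_U$-measurable term which does not involve $J_e$.

  If $e=\{x,\delta\}$, the sum has conditional mean
  $\alpha_x^2/J^U_{x\delta}$. By \eqref{E:green} and \eqref{E:h} its
  derivative is $-(h(x)/w)^2$. This quantity is $\FF_U$-measurable, and
  $\psi_x$ has conditional mean $1$. So the claim holds for both endpoints.

  Now let $e=\{1,2\}\subset B_n$. We are in the model on three vertices with
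  weights $\omega=J^U_{12}$ and $b_k=J^U_{k\delta}$. For the rest of the proof
  $\E$, $\beta$ and the $2\times2$ matrix $g$ refer to this model. Put
  $d=4\beta_1\beta_2-\omega^2$. Multiplying the equations
  $2\beta_1\psi_1=\omega\psi_2+b_1$ and $2\beta_2\psi_2=\omega\psi_1+b_2$
  gives
  \[
    d\,\psi_1\psi_2=b_1b_2+2\omega\beta_\delta=:\Theta .
  \]
  The ratio $g(1,2)/\psi_2=\omega/(\omega b_1+2\beta_1b_2)$ is a function of
  $\beta_1$, and $\E[\psi_2\mid\beta_1]=1$. Since $g(1,2)=\omega/d$, we get
  \[
    \E\,g(1,2)=\E\frac{g(1,2)}{\psi_2}
    =\E\frac{\omega\psi_1}{\Theta}=\E_1\frac{\omega}{\Theta}.
  \]
  The law of $\beta_\delta$ is the same under $\P_1$ and $\P_2$, and does not
  depend on $\omega$. Hence
  $\partial_\omega\E g(1,2)=b_1b_2\,\E_i\Theta^{-2}$ for $i=1,2$.

  This determines the whole matrix. Indeed $(\E g)b=\E\psi=(1,1)$, so the
  symmetric matrix $\partial_\omega\E g$ annihilates $b$. It must therefore
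  equal $-vv^T\,\E_i\Theta^{-2}$, with $v=(b_2,-b_1)$. Thus
  \[
    -\partial_\omega\E\langle\alpha,g\alpha\rangle
    =\E_i\big[(\alpha_1b_2-\alpha_2b_1)^2/\Theta^2\big],
  \]
  which decreases in $\omega$. Finally,
  \[
    \frac{h(1)-h(2)}{w}=\frac{(g\alpha)_1}{(gb)_1}-\frac{(g\alpha)_2}{(gb)_2}
    =\frac{\alpha_1b_2-\alpha_2b_1}{d\,\psi_1\psi_2}. \qedhere
  \]
\end{proof}

The next lemma converts derivatives in the weights into a derivative in $a$.

\begin{lemma}\label{L:gamma}
  Let $\phi$ be bounded, decreasing, convex and $C^1$ on $(0,\infty)$. If $J$
  equals $a$ or has law $\Gamma(a,1)$, then
  $-a\,\partial_a\E\phi(J)\ge c\,\E\big[JL(J)|\phi'(J)|\big]$.
\end{lemma}

\begin{proof}
  The first case is clear. In the second, the L\'evy measure of the gamma
  process gives
  \[
    -\partial_a\E\phi(J)
    =\E\int_0^\infty\big(\phi(J)-\phi(J+z)\big)\frac{e^{-z}}z\,dz .
  \]
  By convexity $\phi(J)-\phi(J+z)\ge z|\phi'(J+z)|$. So the right-hand side is
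  at least the mean of $|\phi'|$ under $\Gamma(a+1,1)$, which is
  $\E[J|\phi'(J)|]/a$.

  To gain the logarithm, let $\gamma_a$ be the density of $J$ and put
  $E_1(y)=\int_y^\infty e^{-z}dz/z$. The right-hand side equals
  $\int|\phi'(x)|\int_0^x\gamma_a(x-y)E_1(y)\,dy\,dx$. Since
  $\gamma_a(x-y)\ge\gamma_a(x)(1-y/x)^{a-1}$, the inner integral is at least
  $\gamma_a(x)xE_1(x)/a$. For $x\le1$ we have $E_1(x)\ge cL(x)$. Now average
  the two bounds.
\end{proof}

Fix $\lambda\in(0,1]$. The quantity that we follow is
\[
  T_n(a,\rho)=\E\log\Big(1+\frac\lambda w\Big)
  =\int_0^\lambda\E\frac1{w+s}\,ds ,
\]
where $\E$ includes the average over $J$. By \eqref{E:w} it converges to a
limit $T_\infty$ as $n\to\infty$.

Let $\E^s$ refer to the graph with one more edge, of weight $s$, from $o$ to
$\delta$. This edge does not change the law of $(m,\bar m)$, and it replaces
the effective weight $w$ by $w+s$. Given $\FF_{\{o,\delta\}}$, the law of
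$\psi_o$ changes from $\IG(w)$ to $\IG(w+s)$. So Lemma~\ref{L:Russo} and
\eqref{E:IG} give, for deterministic weights,
\begin{equation}\label{E:dT}
  -\frac{\partial T_n}{\partial J_e}
  =\int_0^\lambda\E^s\Big[\frac{\psi_i(\nabla_e h)^2}{(w+s)^2}\Big]ds
  =\E\Big[\frac\kappa w\,\psi_i(\nabla_e h)^2\Big],
\end{equation}
where, with $Z^2=w(\psi_o-1)^2/\psi_o$,
\begin{equation}\label{E:kappa}
  \kappa=\int_0^{\lambda/w}(1+t)^{-3/2}e^{-tZ^2/2}\,dt
  \le\min\Big\{2,\ \frac\lambda w,\ \frac2{Z^2}\Big\}.
\end{equation}
We sum \eqref{E:dT} over the killing edges, taking $i=\delta$. For the
ordinary edges we apply Lemma~\ref{L:gamma}, one edge at a time. This gives
\begin{align}
  \cR&:=-\rho\,\partial_\rho T_n
  =\E\Big[\frac\kappa w\sum_x\rho\,h(x)^2\Big],\label{E:R}\\
  \cA&:=-a\,\partial_a T_n
  \ge c\,\E\Big[\frac\kappa w\sum_{e=\{x,y\}\text{ ordinary}}
  J_eL(J_e)(\psi_x+\psi_y)(\nabla_e h)^2\Big].\label{E:A}
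\end{align}

\subsection{Comparing the two derivatives}

We need three lemmas to compare \eqref{E:R} with \eqref{E:A}. The first says
that $\psi$ is rarely much smaller than its typical value, provided we allow
$a$ to increase a little. Put
\[
  p_n(a,\rho,y)=\E\,(1-e^{-y}\psi_o)_+ .
\]
By Jensen's inequality $p_n$ increases with $n$, to a limit $p_\infty$. Also,
\begin{equation}\label{E:p}
  \tfrac12\,\P(\psi_o\le e^{y-1})\le p_n(a,\rho,y)\le\P(\psi_o\le e^y).
\end{equation}

\begin{lemma}\label{L:conc}
  Let $n\le\infty$ and $\rho>0$.
  \begin{enumerate}
  \item[(i)] $p_n(a,\rho,y+\log\rho)$ is non-increasing in $a$ and
    non-decreasing in $\rho$.
  \item[(ii)] If $p_n(a,\rho,y)\le\frac14$ and $0<\eps\le1$, then
    $p_n(ae^\eps,\rho,y-C/\eps)\le\frac12p_n(a,\rho,y)$.
  \end{enumerate}
\end{lemma}

The second says that if much of the mass $m$ lies where $R$ is large, then the
ordinary edges have a large total influence.

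\begin{lemma}\label{L:flow}
  In the setting of Lemma~\ref{L:Russo}, let $0<\sigma_0<\sigma_1\le1$ with
  $N:=\log(\sigma_1/\sigma_0)\ge1$. Then
  \[
    \E\Big[\frac{\one\{w\le\sigma_0\}}{w^2}
    \sum_{x:R(x)\ge\sigma_1}\eta_x m(x)\Big]
    \le\frac C{\sqrt N}\sum_{e\subset B_n}J_eL(J_e)D_e .
  \]
\end{lemma}

These two lemmas use no geometry. They are proved in \S\ref{S:conc} and
\S\ref{S:flow}. The third lets us discard rare vertices from the sum in
\eqref{E:R}. Put
\[
  \nu(x)=\rho\,h(x)/w=\rho\,g(o,x)/\psi_x\le1,
\]
so that $\cR=\E\sum_x\kappa\,\nu(x)h(x)$. Given two thresholds, call
$x\in B_n$ {\bf bad} if $\psi_x$ is at most the first, or if some ordinary
edge at $x$ has weight at most the second. Otherwise call it {\bf good}.

\begin{lemma}\label{L:transport}
  We have $\E\sum_x\nu(x)\le1$. If $q$ is the probability that $o$ is bad for
  $\psi^\infty$, then
  \[
    \limsup_{n\to\infty}\ \E\sum_x\nu(x)\,
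    \one\{x\text{ or one of its neighbors is bad}\}\le Cq .
  \]
\end{lemma}

\begin{proof}
  We have $g\le g^\infty$. By Jensen's inequality and Fatou's lemma, the
  conditional mean of $1/\psi^\infty_x$ given $J$ and $\beta|_{B_n}$ is at
  least $1/\psi_x$. Hence $\E\nu(x)\le\E\nu^\infty(x)$. For any equivariant
  family of events $A_x$, the mass transport principle and \eqref{E:green}
  give
  \[
    \E\sum_x\nu^\infty(x)\one_{A_x}
    =\E\Big[\one_{A_o}\sum_y\frac{\rho\,g^\infty(y,o)}{\psi^\infty_o}\Big]
    \le\P(A_o).
  \]
  The first claim is the case of sure events. Being bad is a closed
  condition, so the second follows by dominated convergence.
\end{proof}

We can now carry out one step of the removal of $\rho$.

\begin{proposition}\label{P:step}
  If $\ell\ge C$ and $T_\infty(a,\lambda e^{-\ell})\le2$, then
  \[
    T_\infty\big(a\exp(3\ell^{-1/4}),\,\lambda e^{-2\ell}\big)
    \le T_\infty(a,\lambda e^{-\ell})+C/\ell .
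  \]
\end{proposition}

\begin{proof}
  We take the two thresholds in the definition of a bad vertex to be
  $\rho e^{\ell/2}$ and $e^{-\ell/4}$.

  \paragraph*{Bad vertices are rare.}
  Markov's inequality gives $\P(w\le\lambda e^{-20})\le T_n/20$. Since
  $\E[1/\psi_o\mid w]=1+1/w$ and $\lambda\le1$, it follows that
  $\P(\psi_o\le\lambda e^{-40})\le T_n/20+2e^{-20}$. Therefore
  \begin{equation}\label{E:Tp}
    T_\infty(a,\rho)\le2\quad\Longrightarrow\quad
    p_\infty(a,\rho,\log\lambda-40)\le\tfrac18 .
  \end{equation}
  Start from \eqref{E:Tp} at $\rho=\lambda e^{-\ell}$, and apply
  Lemma~\ref{L:conc}(ii) $\lceil\ell^{1/4}\rceil$ times with
  $\eps=\ell^{-1/2}$. The parameter grows to at most
  $a'=a\exp(2\ell^{-1/4})$. The level $y$ drops by at most $C\ell^{3/4}$, so
  it stays above $\log\rho+\ell/2+1$. By Lemma~\ref{L:conc}(i) and
  \eqref{E:p},
  \[
    \P(\psi_o^\infty\le\rho e^{\ell/2})\le2^{-\ell^{1/4}}
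  \]
  for all parameters at least $a'$ and all $\rho\le\lambda e^{-\ell}$. Also
  $\P(J_e\le e^{-\ell/4})\le Ce^{-c\ell}$. So throughout this range
  \begin{equation}\label{E:q}
    q\le C\,2^{-\ell^{1/4}} .
  \end{equation}

  \paragraph*{The differential inequality.}
  Let the parameter be at least $a'$, and let
  $\lambda e^{-2\ell}\le\rho\le\lambda e^{-\ell}$. Put
  \[
    \sigma_0=\lambda\ell^2,\qquad\sigma_1=\lambda e^{\ell^5},\qquad
    \sigma_2=\lambda e^{3\ell^5}.
  \]
  We sort the terms of $\cR=\E\sum_x\kappa\nu(x)h(x)$ into five cases, each
  term going to the first case that applies. We use $\E\sum_x\nu(x)\le1$ and
  \eqref{E:kappa} freely.

  \begin{description}
  \item[Case 1.] $h(x)\le\ell^{-2}$ or $w\ge\sigma_0$. Then
    $\kappa h(x)\le2\ell^{-2}$, so these terms contribute at most
    $2\ell^{-2}$.

  \item[Case 2.] $\psi_o\ge\sigma_2$ and $\sigma_1\ge1$. Then
    $\lambda\ge e^{-\ell^5}$ and $\psi_o\ge2$, so
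    $Z^2\ge\rho\sigma_2/4\ge e^{\ell^5-2\ell}/4$. These terms contribute at
    most $\ell^{-2}$.

  \item[Case 3.] $\psi_o\ge\sigma_2$ and $R(x)<\sigma_1<1$. Condition on $J$
    and $\FF_{\{o,\delta\}}$, which fixes $w$ and $R$. By \eqref{E:IG}, the
    probability that $\psi_o\ge\sigma_2$ is at most $\sqrt{w/\sigma_2}$. On
    the other hand $w\le\sigma_1<1$, so the conditional mean of $h(x)$ is at
    least
    \[
      \tfrac12\P(\sigma_1\le\psi_o\le2\sigma_1\mid w)\ge c\sqrt{w/\sigma_1}.
    \]
    Hence these terms contribute at most
    $C\sqrt{\sigma_1/\sigma_2}\,\E\sum_x\nu(x)\le\ell^{-2}$.

  \item[Case 4.] $\psi_o\ge\sigma_2$, $\sigma_1<1$ and $R(x)\ge\sigma_1$. We
    drop the conditions on $\psi_o$, $h$ and $w$. Undoing the change of
    measure in \eqref{E:dT}, we must bound
    \[
      \int_0^\lambda\sum_x\rho\,
      \E^s\Big[\frac{h(x)^2}{(w+s)^2}\one\{R(x)\ge\sigma_1\}\Big]ds .
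    \]
    In the graph with the added edge, $h(x)/(w+s)$ is
    $\FF_{\{x,\delta\}}$-measurable, by \eqref{E:green}. So is $R(x)$, which
    equals $J^U_{x\delta}/J^U_{xo}$ for $U=\{o,x,\delta\}$. We may therefore
    insert a factor $\psi_x$. Now $\psi_xh(x)^2\le\psi_om(x)$, and $\psi_o$
    has mean $1$ given $\FF_{\{o,\delta\}}$. This leaves
    \[
      \int_0^\lambda\E\Big[\frac1{(w+s)^2}
      \sum_{x:R(x)\ge\sigma_1}\rho\,m(x)\Big]ds .
    \]
    By \eqref{E:w}, the part with $w+s>\sigma_0$ is at most
    $\lambda/\sigma_0=\ell^{-2}$. To the rest we apply Lemma~\ref{L:flow} in
    the graph with the added edge, and then \eqref{E:dT} and \eqref{E:A}. The
    result is at most $C\ell^{-5/2}\cA$.

  \item[Case 5.] $h(x)>\ell^{-2}$, $w<\sigma_0$ and $\psi_o<\sigma_2$. Define
    $f$ on $V$ by $f=(h-\frac12\ell^{-2})_+$ at the good vertices of $B_n$,
    and $f=0$ elsewhere. On the support of $f$ we have
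    $\psi_om(x)=h(x)\psi_x\ge\rho/2\ell^2$. Hence by \eqref{E:w},
    \[
      |\operatorname{supp}f|\le2\ell^2\psi_ow/\rho^2\le e^{4\ell^5}.
    \]
    By \eqref{E:growth} and \eqref{E:FK},
    $\sum_x f(x)^2\le Ce^{4\ell^{1/5}}\sum_e(\nabla_e f)^2$. This is the only
    place where the growth of $G$ is used.

    An edge $e$ with $\nabla_e f\ne0$ has a good endpoint $x$. If its other
    endpoint is bad, then $\nabla_e f\le h(x)$. If not, then
    $\nabla_e f\le\nabla_e h$ and $\rho\le e^{-\ell/4}J_e\psi_x$. Moreover
    $h\le2f$ at the good vertices which fall under this case. So by
    \eqref{E:A} the contribution is at most
    \[
      Ce^{4\ell^{1/5}}\Big(e^{-\ell/4}\cA+\E\sum_x\nu(x)
      \one\{x\text{ or one of its neighbors is bad}\}\Big).
    \]
  \end{description}

  We add the five cases, and use Lemma~\ref{L:transport} and \eqref{E:q}. For
  large $\ell$ we find
  \begin{equation}\label{E:diffineq}
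    \cR\le\ell^{-2}\cA+\eps_n,\qquad
    \limsup_{n\to\infty}\eps_n\le C\ell^{-2},
  \end{equation}
  where $\eps_n$ is bounded uniformly in $n$, $\rho$ and the parameter.

  \paragraph*{Integration.}
  For $t\in[\ell,2\ell]$ let $a(t)=a'\exp((t-\ell)/\ell^2)$ and
  $\rho(t)=\lambda e^{-t}$. By \eqref{E:diffineq},
  \[
    \frac d{dt}T_n(a(t),\rho(t))=\cR-\ell^{-2}\cA\le\eps_n .
  \]
  Integrate and let $n\to\infty$. The proposition follows, since $T_\infty$
  is non-increasing in $a$ and $a(2\ell)\le a\exp(3\ell^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:criterion}]
  Take $\lambda=e^\ell\rho$, and apply Proposition~\ref{P:step} with
  $\ell,2\ell,4\ell,\dots$ in turn. If $\ell_0$ is large, then $T_\infty$
  increases by less than $1$ in total, so the proposition remains applicable,
  and $\log a$ increases by less than $\eps$. Thus
  $T_\infty(ae^\eps,\rho_k)\le2$ along a sequence $\rho_k\to0$. By
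  \eqref{E:Tp},
  \[
    p_n(ae^\eps,\rho_k,\log\lambda-40)\le\tfrac18\qquad\text{for all }n,k .
  \]
  Let $k\to\infty$ and then $n\to\infty$. At $\rho=0$ we obtain
  $\P(\psi^\infty_o=0)\le\frac18$. By Theorem~\ref{T:SZ} and ergodicity the
  walk is a.s.\ transient.
\end{proof}

\section{Positive Recurrence for All Subcritical Values of $a$}\label{S:rec}

It remains to see that infinite mass without killing implies large mass with a
little killing.

\begin{proof}[Proof of Theorems~\ref{T:LRRW} and~\ref{T:VRJP}]
  The probability of transience is non-decreasing in the weights
  \cite[Theorem 1]{Pou}, and it equals $0$ or $1$. So there is
  $a_c\in[0,\infty]$ with a.s.\ recurrence below it and a.s.\ transience above
  it. We have $a_c>0$, since both walks are recurrent for small $a$
  \cite{ACK,ST}.

  Let $S_n=\sum_{x\in B_n}m(x)$, computed in $B_n\cup\{\delta\}$. It increases
  to $S=\sum_x m^\infty(x)$. By \eqref{E:w}, the hypothesis of
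  Theorem~\ref{T:criterion} holds as soon as
  \begin{equation}\label{E:finite}
    \E\log(1+e^\ell/S_n)<1
  \end{equation}
  for some $n$. For fixed $n$ the left-hand side is continuous in $\rho\ge0$.
  So it is enough to check \eqref{E:finite} at $\rho=0$, and we take $\rho=0$
  from now on.

  First let $a\to\infty$ with $n$ fixed. Then $J_{xy}/2\beta_x$ tends in
  probability to the inverse of the degree. So $m(x)$ tends to the probability
  that simple random walk from $x$ hits $o$ before leaving $B_n$. The sum of
  these probabilities over $x$ tends to infinity with $n$. Hence
  \eqref{E:finite} holds for large $a$, and $a_c<\infty$.

  Now let $a<a_c$. For neighbors $x,y$ we have
  $g^\infty(x,\cdot)\ge J_{xy}g^\infty(y,\cdot)/2\beta_x$. So the event
  $\{S=\infty\}$ is invariant, and has probability $0$ or $1$. If it had
  probability $1$, then for every $\ell$ the bound \eqref{E:finite} would hold
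  with $n$ large. By Theorem~\ref{T:criterion} the walk would be transient at
  every parameter above $a$, which is false. Thus $S<\infty$ a.s. The walk is
  recurrent, so $S=\sum_x e^{u_x}$ by Theorem~\ref{T:SZ}. This proves
  Theorem~\ref{T:VRJP}.

  For the LRRW we must pass from $e^u$ to $W_{xy}=J_{xy}e^{u_x+u_y}$. Put
  $W_x=\sum_y W_{xy}$, and let $K$ be the degree. In finite volume, with root
  $o$, multiply \eqref{E:density} by the gamma densities and change variables
  from $(J,u)$ to $(W,u)$. For $x\in B_n\setminus\{o\}$, the variable $u_x$
  then appears only in the factor
  \[
    \exp\big(-(Ka+1)u_x-\tfrac12W_xe^{-2u_x}\big).
  \]
  So the variables $W_xe^{-2u_x}$, $x\ne o$, are i.i.d.\ and independent of
  $W$. This persists in the limit. Thus $\sum_{x\ne o}e^{u_x}$ is the sum of
  the $\sqrt{W_x}$ multiplied by independent positive i.i.d.\ factors. It can
  be finite only if $\sum_x\sqrt{W_x}$ is finite, and Theorem~\ref{T:LRRW}
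  follows.
\end{proof}

\section{Concentration of the Environment}\label{S:conc}

In this section we prove Lemma~\ref{L:conc}. The field $\psi$ is not a product
measure. Nevertheless, it satisfies an inequality of Efron--Stein type, with
one term for each edge.

\subsection{Learning the environment from the walk}

Fix deterministic weights. For an edge $e=\{i,j\}$, possibly containing
$\delta$, take $U=e$ and write
\[
  \omega=J^U_{ij},\qquad X=\psi_j/\psi_i,\qquad d_k=m^U_k(\delta).
\]
Given $\FF_e$, the field $\psi$ is determined up to a constant factor by the
single number $X$. Since $\psi_\delta=d_i\psi_i+d_j\psi_j$, formula
\eqref{E:reroot} gives
\begin{equation}\label{E:mixture}
  \P_\delta=d_i\,\P_i+d_j\,\P_j .
\end{equation}
For a bounded function $F$ of the ratios of $\psi$, put
\[
  \VV_e(F)=\E_i\Big[\frac{J_e}\omega
  \Big(d_i\Var_i(F\mid\FF_e)+d_j\Var_j(F\mid\FF_e)\Big)\Big].
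\]

\begin{theorem}\label{T:ES}
  On any finite connected graph, $\Var_\delta F\le\sum_e\VV_e(F)$.
\end{theorem}

We reveal the environment by watching the walk, and add up the increments of
the resulting martingale. Decomposing a variance along a process of posterior
measures is familiar from stochastic localization \cite{Eld}.

\begin{proof}
  Given $\psi$, run a Markov chain $Y$ from $\delta$ which crosses an edge $e$
  from $x$ to $y$ at rate $\frac12J_e\psi_y/\psi_x$. Its total rate at $x$ is
  $\beta_x$. Let $l=(l_x)$ be its local times. As a function of $\psi$, the
  likelihood of the trajectory up to time $t$ is proportional to
  $(\psi_{Y_t}/\psi_\delta)e^{-\langle l,\beta\rangle}$. So the law of $\psi$
  given the trajectory is $\Q^l_{Y_t}$, where $\Q^l_x$ is $\P_x$ tilted by
  $e^{-\langle l,\beta\rangle}$.

  The bounded martingale $M_t=\Q^l_{Y_t}(F)$ converges to $F$, since the whole
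  trajectory determines the rates. It has finite variation on bounded
  intervals, and it jumps only when $Y$ does. Hence
  $\Var_\delta F=\E\sum_t(\Delta M_t)^2$. We show that the jumps across
  $e=\{i,j\}$ contribute at most $\VV_e(F)$.

  Given $\FF_e$, we have $2\beta_i=\text{const}+\omega X$ and
  $2\beta_j=\text{const}+\omega/X$. So under $\Q^l_i(\,\cdot\mid\FF_e)$ the
  density of $X$ is proportional to
  \[
    X^{-3/2}\exp\Big(-\frac\omega2\big((1+l_i)X+(1+l_j)/X\big)\Big).
  \]
  Its mean is $\sqrt{(1+l_j)/(1+l_i)}$, which does not depend on $\FF_e$. But
  $d\Q^l_j/d\Q^l_i$ is proportional to $X$. Therefore $\Q^l_i$ and $\Q^l_j$
  agree on $\FF_e$. In other words, a jump across $e$ tells us nothing about
  $\FF_e$.

  Let $\Phi_k=\Q^l_k(F\mid\FF_e)$ for $k=i,j$. It depends on $l$ only through
  $l_i$ and $l_j$. By the last paragraph and Jensen's inequality,
  \begin{equation}\label{E:jumps}
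    \E\sum_{\text{jumps across }e}(\Delta M_t)^2
    \le\E\sum_{\text{jumps across }e}(\Phi_j-\Phi_i)^2 .
  \end{equation}
  Now watch $Y$ only while it is in $\{i,j\}$. Given $\psi$, we see a
  two-state chain with rates $\frac12\omega X$ and $\frac12\omega/X$. Jumps
  across $e$ occur at $J_e/\omega$ times these rates. So the right-hand side
  of \eqref{E:jumps} equals $\E[(J_e/\omega)\sum(\Phi_j-\Phi_i)^2]$, where the
  sum is now over all jumps of the two-state chain.

  Given $\psi$, this chain starts at $k$ with probability
  $d_k\psi_k/\psi_\delta$. So the joint law of its starting point and of
  $\psi$ is $d_k\P_k$. Given $k$ and $\FF_e$, the value of $\Phi$ at its
  current state is the conditional expectation of $F$ given its past, by the
  same likelihood computation as before. The squared jumps of this martingale
  have expected sum at most $\Var_k(F\mid\FF_e)$.
\end{proof}

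\subsection{A Poincar\'e inequality}

Next we bound $\VV_e$ by an influence.

\begin{lemma}\label{L:poincare}
  Let $F=\chi(\log\psi_o)$, where $\chi$ is Lipschitz and constant near
  $+\infty$ and near $-\infty$. Let $f$ be the convex function which vanishes
  near $+\infty$ and satisfies $s^2f''(s)=\chi'(\log s)^2$. Then, for the walk
  with parameter $a$,
  \[
    \Var F\le-C\,(a\,\partial_a+\rho\,\partial_\rho)\,\E f(\psi_o).
  \]
\end{lemma}

\begin{proof}
  We begin with two facts about a variable $X$ of law $\IG(\omega)$.

  \paragraph*{A variance bound.}
  The variable $v=\log X$ has density proportional to $e^{-P(v)}$, where
  $P(v)=v/2+\omega\cosh v$. The function $P$ is convex, and $|P'|\ge\frac14$
  outside an interval of length at most $\log3$. So $\Var v\le C$. A
  log-concave law on the line has Poincar\'e constant at most $12$ times its
  variance \cite{Bob}. Hence $\mathcal L=\partial_v^2-P'\partial_v$ satisfies
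  $\E(\mathcal L\varphi)^2\ge c\,\E\varphi'^2$. As in the Brascamp--Lieb
  inequality, we also have
  $\E(\mathcal L\varphi)^2=\E\varphi''^2+\E P''\varphi'^2$. Together these
  give $\E(\mathcal L\varphi)^2\ge c\,\E(1+P'')\varphi'^2$.

  For a function $F$ of $v$, solve $\mathcal L\varphi=F-\E F$. Then
  $\Var F=\E(\mathcal L\varphi)^2=-\E F'\varphi'$, and Cauchy--Schwarz gives
  \begin{equation}\label{E:1d}
    \Var F\le C\,\E\frac{F'(v)^2}{1+\omega\cosh v}.
  \end{equation}
  The same holds when $1/X$ has law $\IG(\omega)$.

  \paragraph*{A derivative in $\omega$.}
  We use a change of variables from \cite{Pou}. Let $\gamma$ be the standard
  Gaussian density, and let $b(y)=y/\sqrt{y^2+4\omega}$. The variable
  $y=\sqrt\omega(X-1)/\sqrt X$ has density $(1-b)\gamma$, and
  $X=(1+b)/(1-b)$. Symmetrizing in $y$, we get for $k>0$
  \[
    \E|X-k|=\int\max\big\{(1+k)|b(y)|,\ |k-1|\big\}\gamma(y)\,dy .
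  \]
  With $z=\sqrt\omega\,|k-1|/\sqrt k$, it follows that
  \begin{equation}\label{E:kernel}
    -\partial_\omega\E|X-k|
    =4(1+k)\int_z^\infty\frac{y\,\gamma(y)}{(y^2+4\omega)^{3/2}}\,dy .
  \end{equation}
  This is positive and decreasing in $\omega$. Since $\E X=1$, we conclude
  that $\E\phi(X)$ is decreasing and convex in $\omega$ whenever $\phi$ is
  convex.

  Put $A=z^2+4\omega=\omega(1+k)^2/k$, and restrict the integral in
  \eqref{E:kernel} to $y^2\le z^2+\min\{1,A\}$. This bounds \eqref{E:kernel}
  from below by $c\sqrt{k/\omega}\,\gamma(z)/(1+A)$. The density of $X$ at $k$
  is $\sqrt\omega\,k^{-3/2}\gamma(z)$, and $A\le4\omega\cosh\log k$. Therefore
  \begin{equation}\label{E:dupire}
    -\partial_\omega\E\phi(X)\ge\frac c\omega\,
    \E\frac{X^2\phi''(X)}{1+\omega\cosh v}.
  \end{equation}

  \paragraph*{Deterministic weights.}
  Fix $e=\{i,j\}$ and put $\alpha_k=m^U_k(o)$. By \eqref{E:reroot} we have
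  $\E f(\psi_o)=\E_i\phi(X)$, where
  \[
    \phi(X)=(d_i+d_jX)\,f\Big(\frac{\alpha_i+\alpha_jX}{d_i+d_jX}\Big).
  \]
  This function is convex whenever $f$ is. The weight $J_e$ enters only
  through $\omega$, so $\E f(\psi_o)$ is decreasing and convex in $J_e$. For
  our $f$, differentiating twice gives
  $X^2\phi''(X)=(d_i+d_jX)(\partial_vF)^2$. Apply \eqref{E:dupire}, and then
  \eqref{E:1d} under $\P_i$ and under $\P_j$. We obtain
  \begin{equation}\label{E:Ve}
    \VV_e(F)\le-CJ_e\,\partial_{J_e}\E f(\psi_o).
  \end{equation}
  With Theorem~\ref{T:ES}, this proves the lemma for the VRJP.

  \paragraph*{Gamma weights.}
  Here we must also bound the variance of $\E[F\mid J]$. The law of $\log J_e$
  is log-concave with variance at most $C$. So by \cite{Bob} and
  tensorization,
  \[
    \Var\E[F\mid J]\le C\sum_e\E\big(J_e\,\partial_{J_e}\E[F\mid J]\big)^2 .
  \]
  The derivative in $\omega$ of the logarithm of \eqref{E:IG} has mean $0$ and
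  variance $1/2\omega^2$. Hence by \eqref{E:mixture}, for fixed $J$,
  \[
    \big|J_e\,\partial_{J_e}\E[F\mid J]\big|
    \le\E_i\Big[\frac{J_e}\omega\sum_{k=i,j}d_k\sqrt{\Var_k(F\mid\FF_e)}\Big].
  \]
  Since $J_e\le\omega$ and $\E_i[d_i+d_j]=1$, the square of this is at most
  $\VV_e(F)$. Thus $\Var F\le C\sum_e\E\VV_e(F)$. Now use \eqref{E:Ve}, and
  Lemma~\ref{L:gamma} for the ordinary edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:conc}]
  It is enough to treat finite $n$. Monotonicity in $a$ is Poudevigne's
  theorem, and was seen again in the last proof.

  Let $f$ be decreasing and Lipschitz. We claim that
  \begin{equation}\label{E:ghost}
    -\rho\,\partial_\rho\E f(\psi_o)\le\E\big[\psi_o|f'(\psi_o)|\big].
  \end{equation}
  Take $U=\{x,\delta\}$. Given $\FF_U$, we have
  $\psi_o=m^U_x(o)\psi_x+\text{const}$, where $\psi_x$ has law $\IG(\omega)$
  with $\omega=J^U_{x\delta}$. The description by hitting times shows that
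  $\psi_x/\omega$ decreases stochastically in $\omega$. So
  \[
    -\partial_\omega\E f(\psi_o)
    \le\E\big[|f'(\psi_o)|\,m^U_x(o)\psi_x/\omega\big]
    =\E\big[|f'(\psi_o)|\,g(o,x)\big].
  \]
  Summing over $x$ and using \eqref{E:green} gives \eqref{E:ghost}. It says
  that $\E f(\psi_o/\rho)$ is non-decreasing in $\rho$, which completes (i).

  For (ii), write $p=p_n(a,\rho,y)$ and let $b\ge1$. Apply
  Lemma~\ref{L:poincare} with $\chi$ the projection onto the interval
  $[y-1-b,\,y-1]$. The corresponding $f$ vanishes on $[e^{y-1},\infty)$, and
  it satisfies $0\le f\le b$ and $s|f'(s)|\le1$. At every parameter in
  $[a,ae^\eps]$ we have $\P(\psi_o\le e^{y-1})\le2p\le\frac12$, by (i) and
  \eqref{E:p}. Hence $\E f(\psi_o)\le2bp$, the right-hand side of
  \eqref{E:ghost} is at most $2p$, and
  \[
    \Var F\ge b^2\,\P(\psi_o\le e^{y-1-b})\,\P(\psi_o\ge e^{y-1})
    \ge\tfrac12b^2\,p_n(ae^\eps,\rho,y-1-b).
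  \]
  Integrate the inequality of Lemma~\ref{L:poincare} with respect to $\log a$.
  We get
  \[
    \tfrac12\eps b^2\,p_n(ae^\eps,\rho,y-1-b)\le C(b+\eps)p .
  \]
  It remains to take $b$ to be a large multiple of $1/\eps$.
\end{proof}

\section{The Flow from the Origin}\label{S:flow}

Finally we prove Lemma~\ref{L:flow}. There is a natural flow from $o$ to
$\delta$ along which $R$ increases. To reach the vertices with
$R\ge\sigma_1$ it has to cross many levels of $\log R$, and we show that these
crossings produce influence.

\begin{proof}[Proof of Lemma~\ref{L:flow}]
  Let
  \[
    I_{xy}=J_{xy}\big(m(x)\bar m(y)-\bar m(x)m(y)\big)/w .
  \]
  Since $Hm=H\bar m=0$ outside $\{o,\delta\}$, this is a flow from $o$ to
  $\delta$. It sends $\eta_xm(x)/w$ from $x$ to $\delta$, so it has total
  strength $1$. It is directed towards increasing $R$, so $|I_e|\le1$.

  Let $\Psi$ be the projection of $\log(R/\sigma_0)$ onto $[0,N]$, and put
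  $\Delta_e=\nabla_e\Psi$. As $R(o)=0$, summation by parts gives
  \begin{equation}\label{E:parts}
    \frac Nw\sum_{x:R(x)\ge\sigma_1}\eta_xm(x)
    \le\frac1w\sum_x\eta_xm(x)\Psi(x)=\sum_{e\subset B_n}|I_e|\Delta_e .
  \end{equation}
  Write $\zeta=\one\{w\le\sigma_0\}/w$ and $B=\sqrt N$. We will prove that
  \begin{align}
    \E\big[\zeta|I_e|\min\{\Delta_e,1\}\big]&\le CJ_eD_e,\label{E:small}\\
    \E\big[\zeta|I_e|\one\{\Delta_e\ge B\}\big]
    &\le Ce^{-B/4}\sqrt{J_e}\,D_e .\label{E:large}
  \end{align}
  Let us first see that this is enough. The left-hand side of \eqref{E:large}
  is at most $CJ_eL(J_e)D_e/B$. This follows from \eqref{E:large} if
  $J_e\ge e^{-B/4}$, and from \eqref{E:small} otherwise. Since
  $\Delta_e\le B\min\{\Delta_e,1\}+N\one\{\Delta_e\ge B\}$, we get
  $\E[\zeta|I_e|\Delta_e]\le C\sqrt N\,J_eL(J_e)D_e$. With \eqref{E:parts}
  this is the lemma.

  \paragraph*{A lower bound for the influence.}
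  Name the endpoints of $e$ so that $R(j)\le R(i)$, and put
  $\theta=1-R(j)/R(i)$. Condition on $\FF_{\{o,\delta\}}$, and suppose that
  $w\le\sigma_0$. The density of $\psi_o$ at $s\in[w/2,2/w]$ is at least
  $c\sqrt w\,s^{-3/2}$. When $\psi_o=s$ we have
  \[
    \psi_i+\psi_j\ge\bar m(i)+s\,m(j),\qquad
    \nabla_eh=\frac{s\,(R(i)-R(j))}{(s+R(i))(s+R(j))},
  \]
  and the last expression is at least $c\theta$ for $R(j)/2\le s\le2R(i)$. So
  Lemma~\ref{L:Russo} gives $D_e\ge c\,\E[\zeta k_e]$, where
  \begin{equation}\label{E:k}
    k_e=\frac{\theta^2}{\sqrt w}\,\max\Big\{\sqrt s\,m(j)+\frac{\bar m(i)}{\sqrt s}
    \ :\ s\in[R(j),R(i)]\cap[w,1/w]\Big\}.
  \end{equation}
  The maximum over an empty set is taken to be $0$. Note that
  $[\sigma_0,\sigma_1]\subset[w,1/w]$.

  \paragraph*{Proof of \eqref{E:large}.}
  If $\Delta_e\ge B$, then $\theta\ge\frac12$, and \eqref{E:k} allows two
  values of $s$ whose ratio is $e^B$. Use the larger in the first term and the
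  smaller in the second, and take the geometric mean. This gives
  \[
    k_e\ge ce^{B/4}\sqrt{m(j)\bar m(i)/w}\ge ce^{B/4}\sqrt{|I_e|/J_e}
    \ge ce^{B/4}|I_e|/\sqrt{J_e}.
  \]

  \paragraph*{Proof of \eqref{E:small}.}
  We treat the two possible namings of the endpoints separately. Fix one, with
  $i\ne o$, and condition on $\FF_U$ for $U=\{o,i,\delta\}$. Put
  $\alpha=J^U_{io}$ and $b=J^U_{i\delta}$. Let $\xi$ be the $(i,i)$ entry of
  the inverse of $H$ restricted to $B_n\setminus\{o\}$. Apply
  Theorem~\ref{T:restrict} in the graph where $o$ and $\delta$ are identified.
  It shows that $(\alpha+b)\xi$ has law $\IG(\alpha+b)$. In particular
  \begin{equation}\label{E:xi}
    \E\xi\le1/b,\qquad\P(\xi\ge t)\le t^{-1/2}.
  \end{equation}

  All the remaining quantities are functions of $\xi$. We have
  \[
    m(i)=\alpha\xi,\qquad\bar m(i)=b\xi,\qquad R(i)=b/\alpha,\qquad
    w=J^U_{o\delta}+\alpha b\xi ,
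  \]
  as well as $m(j)=m^U_o(j)+\alpha\xi\,m^U_i(j)$ and
  $\bar m(j)=m^U_\delta(j)+b\xi\,m^U_i(j)$. Put
  $z=b\,m^U_o(j)-\alpha\,m^U_\delta(j)$, which does not depend on $\xi$. The
  condition $R(j)<R(i)$ means that $z>0$, and then
  \[
    |I_e|=J_ez\,\frac\xi w,\qquad\theta=\frac z{b\,m(j)} .
  \]

  As $\xi$ increases, so do $w$, $\xi/w$ and $R(j)$, while $\theta$ decreases.
  So the two functions
  \[
    f_1=\zeta\,\theta\,\one\{R(j)<\sigma_1,\ R(i)>\sigma_0\},\qquad
    f_2=\min\Big\{\frac1{\sqrt{\alpha bw}},\ \frac1{bw}\Big\}
  \]
  are both decreasing in $\xi$. We have
  $\zeta\min\{\Delta_e,1\}\le2f_1$. Taking $s=\min\{R(i),1/w\}$ in
  \eqref{E:k} gives $\zeta k_e\ge zf_1f_2$. Two applications of Chebyshev's
  association inequality now yield
  \[
    \E\big[\zeta|I_e|\min\{\Delta_e,1\}\big]\le2J_ez\,\E f_1\;\E[\xi/w],
    \qquad\E[\zeta k_e]\ge z\,\E f_1\;\E f_2 .
  \]

  It remains to check that $\E[\xi/w]\le C\,\E f_2$. Let $\xi_*$ be the median
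  of $\xi$, and let $w_*$ be the corresponding value of $w$. Since $\xi/w$ is
  increasing, at least half of its mean comes from $\{\xi\ge\xi_*\}$. So by
  \eqref{E:xi},
  \[
    \E\frac\xi w\le2\,\E\min\Big\{\frac\xi{w_*},\frac1{\alpha b}\Big\}
    \le4\min\Big\{\frac1{\sqrt{\alpha bw_*}},\frac1{bw_*}\Big\}
    =4f_2(\xi_*)\le8\,\E f_2 . \qedhere
  \]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and D. J. Barsky, Sharpness of the phase transition
  in percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{AG} M. Aizenman and G. Grimmett, Strict monotonicity for critical
  points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63
  (1991).

\bibitem{ACK} O. Angel, N. Crawford and G. Kozma, Localization for linearly
  edge reinforced random walks. \emph{Duke Math. J.} 163 (2014).

\bibitem{BS} A.-L. Basdevant and A. Singh, Continuous-time vertex reinforced
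  jump processes on Galton--Watson trees. \emph{Ann. Appl. Probab.} 22 (2012).

\bibitem{Bob} S. G. Bobkov, Isoperimetric and analytic inequalities for
  log-concave probability measures. \emph{Ann. Probab.} 27 (1999).

\bibitem{CSC} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les
  groupes et les vari\'et\'es. \emph{Rev. Mat. Iberoamericana} 9 (1993).

\bibitem{DST} M. Disertori, C. Sabot and P. Tarr\`es, Transience of
  edge-reinforced random walk. \emph{Comm. Math. Phys.} 339 (2015).

\bibitem{DSZ} M. Disertori, T. Spencer and M. R. Zirnbauer, Quasi-diffusion in
  a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.} 300
  (2010).

\bibitem{Eld} R. Eldan, Thin shell implies spectral gap up to polylog via a
  stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{Gri} R. Grigorchuk, On the gap conjecture concerning group growth.
  \emph{Bull. Math. Sci.} 4 (2014).

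\bibitem{LW} G. Letac and J. Weso\l owski, Multivariate reciprocal inverse
  Gaussian distributions from the Sabot--Tarr\`es--Zeng integral.
  \emph{J. Multivariate Anal.} 175 (2020).

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}.
  Cambridge University Press, 2016.

\bibitem{MR} F. Merkl and S. W. W. Rolles, A random environment for linearly
  edge-reinforced random walks on infinite graphs. \emph{Probab. Theory
  Related Fields} 138 (2007).

\bibitem{Pem} R. Pemantle, Phase transition in reinforced random walk and RWRE
  on trees. \emph{Ann. Probab.} 16 (1988).

\bibitem{Pou} R. Poudevigne-Auboiron, Monotonicity and phase transition for
  the VRJP and the ERRW. \emph{J. Eur. Math. Soc.} 26 (2024),
  arXiv:1911.02181.

\bibitem{PW} R. Poudevigne-Auboiron and P. Wildemann, $H^{2|2}$-model and
  vertex-reinforced jump process on regular trees: infinite-order transition
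  and an intermediate phase. \emph{Comm. Math. Phys.} 405 (2024).

\bibitem{ST} C. Sabot and P. Tarr\`es, Edge-reinforced random walk,
  vertex-reinforced jump process and the supersymmetric hyperbolic sigma
  model. \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{STZ} C. Sabot, P. Tarr\`es and X. Zeng, The vertex reinforced jump
  process and a random Schr\"odinger operator on finite graphs.
  \emph{Ann. Probab.} 45 (2017).

\bibitem{SZ} C. Sabot and X. Zeng, A random Schr\"odinger operator associated
  with the vertex reinforced jump process on infinite graphs.
  \emph{J. Amer. Math. Soc.} 32 (2019).

\end{thebibliography}

\end{document}
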